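\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\su}{\mathfrak{su}(2)}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\eps}{\varepsilon}

\title{Instanton homology and Gordian distances of torus knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

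\begin{document}

\begin{abstract}
Using the Chern--Simons filtration on instanton homology, we show that torus knots $T(p,q)$ and $T(p',q')$ of different braid index have Gordian distance at least $\max\{q,q'\}/100$, although infinitely many such pairs cobound a surface of genus one. For every $d$, this determines the pairs of torus knots at distance $d$ up to finitely many exceptions. We also prove that $u(K\#J)>u(K)/16$ for every non-trivial algebraic knot $K$ and every knot $J$.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{Gordian distance} $u(K,J)$ is the smallest number of crossing changes that turn the knot $K$ into the knot $J$. Kronheimer and Mrowka proved that the torus knot $T(p,q)$ lies at distance $(p-1)(q-1)/2$ from the unknot \cite{KM93}. The distance between two torus knots is far less well understood.

Most known lower bounds come from signatures \cite{GG,Fel} or from concordance invariants in knot homology theories \cite{BL,FP}. These also bound the \emph{cobordism distance}, the minimal genus of a smooth cobordism between the two knots. Further bounds come from torsion in Khovanov and knot Floer homology \cite{AD,AE}. Lewark, Marino and Zibrowius \cite{LMZ} merged the two kinds of Khovanov bounds into one invariant $\lambda^0$, and tested it on torus knots. They point out that $\lambda^0$ charges no more for a long twist in two oppositely oriented strands than for one crossing change, and that it is therefore often small.

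In this paper, we use a filtration on instanton homology to prove that torus knots of different braid index are always far apart. Throughout, $T(p,q)$ is the positive torus knot with coprime parameters $2\le p<q$, so its braid index is~$p$.

\begin{theorem}\label{thm:torus}
If $p\ne p'$, then
\[
u\bigl(T(p,q),T(p',q')\bigr)\ \ge\ \frac{\max\{q,q'\}}{100}.
\]
\end{theorem}

For example, the knots $T(2n+1,4n+6)$ and $T(2n+3,4n+2)$ have cobordism distance one for all $n\ge1$ \cite{Baa,FP}. No lower bound for their Gordian distance that grows with $n$ seems to have been known. We obtain
\[
\frac{4n+6}{100}\ \le\ u\bigl(T(2n+1,4n+6),\,T(2n+3,4n+2)\bigr)\ \le\ 10n+1 .
\]
For the upper bound, pass through $T(2n+1,4n+1)$ and use Feller's theorem \cite{Fel}: if $p\le p'$ and $q\le q'$, then the distance between $T(p,q)$ and $T(p',q')$ is the difference of their genera. So the order of growth in Theorem~\ref{thm:torus} is optimal, and no function of the cobordism distance bounds the Gordian distance of torus knots.

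Feller and Park listed the pairs of torus knots at Gordian distance one \cite{FP}. Theorem~\ref{thm:torus} extends this to every distance, up to a finite set.

\begin{corollary}\label{cor:finite}
Let $d\ge1$. With finitely many exceptions, the pairs of torus knots at Gordian distance $d$ are the pairs $\{T(p,q),T(p,q')\}$ with $(p-1)|q-q'|=2d$, and their mirror images.
\end{corollary}

Our second result concerns connected sums. Brittenham and Hermiller showed that the unknotting number is not additive \cite{BH25}. Their first example was $T(2,7)\#-T(2,7)$, where $-K$ denotes the reversed mirror image of $K$. Additivity is now known to fail for every non-trivial torus knot and a suitable partner \cite{BH26,DKT}. Very little is known about how badly it can fail. The knot $T(2,2n+1)\#-T(2,2n+1)$ is slice and alternating, and to our knowledge the best lower bound for its unknotting number was $2$, which holds for all composite knots \cite{Sch}. We show that for knots of plane curve singularities, at most a constant factor can be lost.

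\begin{theorem}\label{thm:sum}
For every non-trivial algebraic knot $K$ and every knot $J$,
\[
u(K\#J)\ >\ \frac{u(K)}{16}.
\]
If $K=T(p,q)$, then $u(K\#J)\ge pq/32$.
\end{theorem}

\begin{corollary}\label{cor:twist}
Let $K_n$ be obtained from a knot by $n$ full twists along a fixed unknot in its complement. There is a constant $C$ such that $u(K_n\#J)\ge u(K_n)/16-C$ for all $n\in\Z$ and all knots $J$.
\end{corollary}

Both theorems rest on one estimate. Given a framed knot $K$, we perturb the Chern--Simons functional by a function of the holonomy along $K$ whose gradient has norm at most $\eps$. The critical points correspond to $\SU$-representations of the knot group whose meridian has angle at most $\eps$. A crossing change induces chain maps between the Floer complexes,
\[
\varphi\colon C(K_+)\longrightarrow C(K_-),\qquad
\bar\varphi\colon C(K_-)\longrightarrow C(K_+),
\]
with $\bar\varphi\circ\varphi\simeq\mathrm{id}$. The two functionals differ by an amount of order $\eps$. Nevertheless, we arrange that each map raises the filtration by essentially at most $\eps^2$, and the homotopy by at most $2\eps^2$.

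For torus knots, the gaps between critical values have order $\eps$, so bridging one takes about $1/\eps$ crossing changes. The first non-abelian representation of $T(p,q)$ appears at angle $\pi/pq$, which leads to Theorem~\ref{thm:sum}. Further arcs of representations appear at the subsequent multiples of $\pi/pq$, and the first one to be missing is at $\pi/q$. Detecting this missing arc leads to Theorem~\ref{thm:torus}.

The tools have a long history. Perturbations along a solid torus are due to Floer \cite{Flo,BD}, and were applied to knot groups in \cite{KM04}. Our formula for the critical values is a variant of one by Kirk and Klassen \cite{KK}. A quadratic dependence on the meridional holonomy already occurs in the energy formula for singular instantons \cite{KM93}, whose Floer theory is developed in \cite{Imo}. The Chern--Simons filtration has been applied to homology cobordism \cite{Dae,NST}, and comparing action windows is a standard technique in symplectic topology \cite{Ush}. Closest to this paper are the work of Daemi and Scaduto on clasp numbers \cite{DS}, and that of Imori, Park and Taniguchi on ribbon concordance and the signs of unknotting operations \cite{IPT}. Doubling a ribbon concordance is an idea from \cite{Zem,DLVW}.

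We have not tried to optimise the constants. Our results do not decide whether $u(K\#J)\ge u(K)$, and they do not determine the order of the Gordian distance when $|p-p'|$ is large.

\subsection*{Structure of the paper}
Section~\ref{sec:review} states the analytic results that we quote. In Section~\ref{sec:spec}, we define the set $\Spec_g(K)$ of critical values, express it in terms of representations, and bound how far it moves under crossing changes. Section~\ref{sec:torus} proves Theorem~\ref{thm:torus}, and Section~\ref{sec:sums} proves Theorem~\ref{thm:sum}.

\section{A review of instanton homology}\label{sec:review}

We identify $\SU$ with the unit quaternions, and $\su$ with the imaginary quaternions with their usual inner product. For $|v|=1$ and $a\in[0,\pi]$, we call $a$ the \emph{angle} of $e^{av}$. All chain complexes have coefficients in $\F_2$.

\subsection{The filtered complex}

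Let $Y$ be the oriented $3$-torus, and let $E\to Y$ be the Hermitian bundle of rank two whose first Chern class is dual to a circle factor. Fix a ball $B\subset Y$ and a connection on $\det E$ that is trivial over $B$. Let $\mathcal A$ be the space of connections on $E$ with this determinant. We write $F_A$ for the traceless part of the curvature. Holonomies along loops in $B$ lie in $\SU$.

Let $\mathcal B$ be the quotient of $\mathcal A$ by the identity component of the determinant-one gauge group. We normalise the Chern--Simons functional $\CS\colon\mathcal B\to\R$ by
\[
d\CS_A(\alpha)=\int_Y\langle F_A\wedge\alpha\rangle .
\]
Modulo all determinant-one gauge transformations, $\CS$ has period $2\pi^2$ and two critical points, whose values differ by half a period. Both are irreducible and non-degenerate \cite[Section~4]{KM11}. So the critical points in $\mathcal B$ form a sequence $\vartheta_j$, $j\in\Z$, and we may assume $\CS(\vartheta_j)=\pi^2j$.

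A \emph{holonomy perturbation} $h\colon\mathcal B\to\R$, in the sense of \cite[Section~3]{KM11}, has a derivative of the form $dh_A(\alpha)=\int_Y\langle V_h(A)\wedge\alpha\rangle$ for an $\su$-valued $2$-form $V_h(A)$. These perturbations form a Banach space whose norm controls $\sup|h|$ and $\sup|V_h|$.

Let $L$ be the sum of $\CS$ and a holonomy perturbation, not necessarily small, such that $L$ has no reducible critical points. Its critical set is compact modulo gauge, so its critical values form a closed subset of $\R$. There are arbitrarily small further perturbations $h$ that are \emph{regular}, meaning that the critical points and gradient trajectories of $L+h$ are cut out transversely.

For regular $h$, the Floer complex $C(L+h)$ is generated by the critical points in $\mathcal B$. It is finitely generated in each degree, and its differential decreases $L+h$ \cite{Don,KM11}. We write $\HF^{(s,s']}(L+h)$ for the homology of the subquotient generated by the critical points with values in $(s,s']$.

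\begin{proposition}\label{prop:local}
Let $s_-<s_+$.
\begin{enumerate}[(i)]
\item If $L$ has no critical value in $[s_-,s_+]$, then neither does $L+h$ for small $h$.
\item Suppose that the only critical value of $L$ in $[s_-,s_+]$ is an interior point $s$. Suppose also that the critical set $M$ at this level is \emph{Morse--Bott}, that is, a compact manifold whose tangent spaces are the kernels of the Hessian. Then there are arbitrarily small regular $h$ with $\HF^{(s_-,s_+]}(L+h)\cong H_*(M;\F_2)$.
\end{enumerate}
\end{proposition}

Part (i) follows from compactness. Part (ii) is the local calculation that underlies the Morse--Bott spectral sequence; see \cite{Fuk,AB} and \cite[Section~4]{BS}. One takes for $h$ a small multiple of a perturbation that restricts to a Morse--Smale function on $M$. Trajectories between the resulting critical points have small energy and so stay close to $M$, where normal non-degeneracy identifies them with Morse trajectories. The argument is the same for $L$ as for $\CS$.

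\subsection{Continuation maps}

Give $Z=\R\times Y$ the product metric. The downward gradient flow equation of $\CS+h$ is $(F_A+V_h(A))^+=0$.

An \emph{interior perturbation} \cite[Section~3]{Kro} is a sum of terms
\[
y\longmapsto\beta(y)\otimes H\bigl(\Hol_{c(\cdot,y)}(A)\bigr).
\]
Here $\beta$ is a $2$-form supported in a ball $U\subset Z$, and $H\colon\SU\to\su$ is smooth and equivariant. The map $c\colon S^1\times U\to Z$ is a family of loops with $c(0,y)=y$, such that each $c(\theta,\cdot)$ is a submersion.

Consider two regular functionals $L_\pm+h_\pm$ as above. A \emph{continuation equation} between them is an equation $(F_A+\Omega(A))^+=0$ on $Z$. The term $\Omega$ is the sum of the two translation-invariant perturbation terms, cut off to the respective ends, and a compactly supported interior perturbation.

\begin{proposition}[{\cite[Section~3]{Kro}, \cite[Section~3]{KM11}, \cite[Chapter~4]{ME}}]\label{prop:cont}
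After adding arbitrarily small compactly supported perturbations to the equations, the following hold.
\begin{enumerate}[(i)]
\item A continuation equation induces a chain map $C(L_-+h_-)\to C(L_++h_+)$. A translation-invariant equation induces the identity.
\item Linear interpolation between two continuation equations with the same ends induces a homotopy between their chain maps.
\item The map of a concatenation of two equations is homotopic to the composition of their maps. The homotopy is induced by the family of equations in which the length of the neck tends to infinity.
\end{enumerate}
In each case, a non-zero matrix entry from $x$ to $y$ implies that one of the equations involved has a solution with limits $x$ at $-\infty$ and $y$ at $+\infty$.
\end{proposition}

The term $\Omega$ need not be small: compactness uses only that it is uniformly bounded. No reducible solutions occur, because all limits are irreducible.

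\section{The invariant $\Spec_g$}\label{sec:spec}

We first define the invariant and explain how to compute it. Then we prove the main estimate, Theorem~\ref{thm:stability}.

\subsection{Definition and basic properties}

A \emph{test function of slope $\eps$}, where $0<\eps<\pi$, is a smooth, even, $2\pi$-periodic function $g\colon\R\to\R$ with $|g'|\le\eps$. It defines a smooth class function $\hat g(e^{bv})=g(b)$ on $\SU$. The gradient of $\hat g$ is the equivariant map
\[
H\colon\SU\to\su,\qquad H(e^{bv})=g'(b)\,v ,
\]
which satisfies $|H|\le\eps$.

Let $S^1=\R/\Z$. Fix a non-negative $2$-form $\nu$ of integral one, supported in the interior of $D^2$. Represent a framed knot $K$ by a \emph{tube}, that is, an orientation-preserving embedding $\iota\colon S^1\times D^2\to B$. Set
\[
W_\iota(A)=\int_{D^2}\hat g\bigl(\Hol_{\iota(\cdot,z)}(A)\bigr)\,\nu(z),
\qquad
L_\iota=\CS-W_\iota .
\]
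Our sign convention is that the connection form $-ib\,d\theta$ has holonomy $e^{ib}$. The formula for the variation of holonomy gives
\begin{equation}\label{eq:gradient}
(dL_\iota)_A(\alpha)=\int_Y\bigl\langle\bigl(F_A+H(\Hol A)\,\nu\bigr)\wedge\alpha\bigr\rangle ,
\end{equation}
where $\Hol A$ is the holonomy along the circle through the given point of the tube. Critical points are projectively flat outside $B$, and hence irreducible.

\begin{definition}
Let $\Spec_g(K)\subset\R$ be the set of critical values of $L_\iota$. A value $s\in\Spec_g(K)$ is \emph{$\ell$-isolated} if there is no other critical value in $(s-\ell,s+\ell)$ and, for every choice of tube, the critical set at level $s$ is a Morse--Bott copy of $\SO$.
\end{definition}

Let $\pi_K$ be the knot group, with meridian $\mu$ and Seifert longitude $\lambda_0$. If $K$ has framing $f$, its framed longitude is $\lambda=\lambda_0\mu^f$. Put
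\[
R_g(K)=\bigl\{\rho\colon\pi_K\to\SU\ \bigm|\ \rho(\mu)=\exp H(\rho(\lambda))\bigr\}.
\]
Any representation can be conjugated so that $\rho(\mu)=e^{ia}$ and $\rho(\lambda)=e^{ib}$ with $a\in[0,\pi]$. It then lies in $R_g(K)$ if and only if
\begin{equation}\label{eq:critical}
a=g'(b).
\end{equation}
First-order deformations of $\rho$ are cocycles $\pi_K\to\su$. We call a non-abelian representation \emph{rigid} if every cocycle along which the meridian angle is stationary is a coboundary.

\begin{lemma}\label{lem:critical}
\begin{enumerate}[(i)]
\item The critical set of $L_\iota$ is identified with $\Z\times R_g(K)$.
\item Suppose that $\rho\in R_g(K)$ is joined to the trivial representation by a piecewise smooth path of representations with $\mu\mapsto e^{ia}$ and $\lambda\mapsto e^{ib}$. Let $(a,b)\in\R^2$ start at $(0,0)$ and end at a solution $(a_1,b_1)$ of \eqref{eq:critical}. Then the critical values over $\rho$ are the numbers $S(\rho)+\pi^2j$, $j\in\Z$, where
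\[
S(\rho)=\int a\,db-g(b_1).
\]
\item If $\rho\in R_g(K)$ is rigid and $g'$ is constant near the corresponding $b$, then the conjugacy class of $\rho$ gives Morse--Bott copies of $\SO$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is Floer's observation; compare \cite{BD,KM04}. By \eqref{eq:gradient}, a critical point $A$ is projectively flat outside the tube. The complement of the tube is the connected sum of $Y$ and the knot exterior, and each $\vartheta_j$ has stabiliser $\pm1$. So the restriction of $A$ amounts to one of the $\vartheta_j$ together with a homomorphism $\rho\colon\pi_K\to\SU$.

On the tube, $F_A=-H(\Hol A)\nu$ vanishes in the circle direction, so $\Hol A$ is parallel. Trivialise the bundle over $[0,1]\times D^2$ by parallel transport from a boundary point, first along rays in the disc and then along the circles. In this trivialisation, the gluing map is $\rho(\lambda)$ and the connection form is $-H(\rho(\lambda))\eta$, for a fixed primitive $\eta$ of $\nu$. Hence $A$ is determined on the tube by $\rho(\lambda)$, and its meridional holonomy is $\exp H(\rho(\lambda))$. Conversely, this formula extends every $\rho\in R_g(K)$ over the tube.

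(ii) Realise the path by connections $A_t$ that start at $\vartheta_j$, are projectively flat outside the tube, and equal $-i(b\,d\theta+a\eta)$ on it. The curvature is $-ia\nu$, so $\frac{d}{dt}\CS(A_t)=a\dot b$. At the end of the path, $W_\iota=g(b_1)$.

(iii) The argument for (i) holds equally to first order. Since $\vartheta_j$ is non-degenerate, it embeds the kernel of the Hessian in the space of cocycles that satisfy the linearisation of $\rho(\mu)=\exp H(\rho(\lambda))$. As $g''(b)=0$, the meridian angle is stationary along such a cocycle. By rigidity, the cocycle is tangent to the conjugacy class.
\end{proof}

Two tubes for the same framed knot differ by an isotopy supported in $B$, so $\Spec_g(K)$ is an invariant of framed knots.

\subsection{Relationship with Gordian distances}

The trace of a crossing change is an immersed annulus in $\R\times B$ with one transverse double point. Transporting a framing along its normal bundle changes the framing by $\pm2$, according to the sign of the crossing change. We call the result the \emph{induced framing}.

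\begin{theorem}\label{thm:stability}
Let $g$ be a test function of slope $\eps$, let $K_0$ be a framed knot, and let $s\in\Spec_g(K_0)$ be $\ell$-isolated. Let $R$ be a ribbon knot. Suppose that $K_1$ is obtained from $K_0\#R$ by $d$ crossing changes and carries the induced framing. If $2d\eps^2<\ell$, then
\[
\Spec_g(K_1)\cap[s-d\eps^2,\,s+d\eps^2]\ne\varnothing .
\]
\end{theorem}

Changing the crossing of a small kink alters the framing by $+2$ or $-2$, as we please, and preserves the knot type. Therefore:

\begin{corollary}\label{cor:stability}
If $K_0$ and $K_1$ have the same framing, then the conclusion of Theorem~\ref{thm:stability} holds with $d=2u(K_0,K_1)$.\qed
\end{corollary}

For the proof, we extend the perturbation over the trace of the crossing changes.

\begin{definition}
A \emph{thick annulus} from a tube $\iota_-$ to a tube $\iota_+$ is an orientation-preserving immersion $\Phi\colon\R\times S^1\times D^2\to\R\times B$ with $\Phi(t,\theta,z)=(t,\iota_\pm(\theta,z))$ for $\pm t\gg0$.

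For $x=(t,\theta,z)$ and a connection $A$ on $Z$, let $\Hol_x(A)$ be the holonomy along the loop $\theta'\mapsto\Phi(t,\theta+\theta',z)$. Define an $\su$-valued $2$-form on $Z$ by
\[
\omega_\Phi(A)_y=\sum_{x\in\Phi^{-1}(y)}H(\Hol_x(A))\,\Phi_*\nu_x .
\]
The \emph{overlap} of two thick annuli with the same ends is
\[
I(\Phi,\Psi)=\int_{y\in Z}\ \sum_{x\in\Phi^{-1}(y)}\ \sum_{x'\in\Psi^{-1}(y)}\bigl|\Phi_*\nu_x\wedge\Psi_*\nu_{x'}\bigr| .
\]
\end{definition}

On the ends, $\omega_\Phi$ is the perturbation term in \eqref{eq:gradient}. A partition of unity writes the remaining part as an interior perturbation. So once the cut-off terms of small regular perturbations $h_\pm$ are added, $(F_A+\omega_\Phi(A))^+=0$ is a continuation equation. We refer to these terms, and to the small perturbations in Proposition~\ref{prop:cont}, as \emph{auxiliary}.

Since $\nu\wedge\nu=0$, an embedding has $I(\Phi,\Phi)=0$. If $\Phi$ is a sufficiently thin thickening of an annulus with $d$ transverse double points, then
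\begin{equation}\label{eq:overlap}
I(\Phi,\Phi)=2d .
\end{equation}
Indeed, near a double point the $D^2$-coordinates $z,z'$ of the two sheets form a chart, in which $|\nu(z)\wedge\nu(z')|$ has integral one. The two sheets are counted in both orders.

\begin{lemma}\label{lem:energy}
Let $\Phi,\Psi$ be thick annuli from $\iota_-$ to $\iota_+$, and let $\omega=(1-\sigma)\omega_\Phi+\sigma\omega_\Psi$ with $\sigma\in[0,1]$. If the continuation equation defined by $\omega$ has a solution from $x$ to $y$, then
\begin{multline*}
(L_{\iota_+}+h_+)(y)-(L_{\iota_-}+h_-)(x)\\
\le\frac{\eps^2}{2}\Bigl((1-\sigma)^2I(\Phi,\Phi)+2\sigma(1-\sigma)I(\Phi,\Psi)+\sigma^2I(\Psi,\Psi)\Bigr)+o(1).
\end{multline*}
The error tends to zero with the auxiliary terms, uniformly in $\sigma$ and in the solution.
\end{lemma}

\begin{proof}
Choose $T$ such that both annuli are products outside $Z_T=[-T,T]\times Y$, and such that the equation is the downward gradient flow there. The functionals decrease along the two ends, and $h_\pm$ are small. So it suffices to bound $L_{\iota_+}(A_T)-L_{\iota_-}(A_{-T})$, where $A_t$ is the restriction of the solution $A$ to $\{t\}\times Y$.

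By the definition of $\CS$,
\begin{equation}\label{eq:FF}
\frac12\int_{Z_T}\langle F_A\wedge F_A\rangle=\CS(A_T)-\CS(A_{-T}).
\end{equation}
For fixed $z$, the variation of holonomy along the annulus $\Phi(\cdot,\cdot,z)$ is
\[
\frac{d}{dt}\,\hat g\bigl(\Hol_{(t,0,z)}(A)\bigr)
=-\int_{S^1}\bigl\langle(\Phi^*F_A)(\partial_t,\partial_\theta),\,H(\Hol_{(t,\theta,z)}(A))\bigr\rangle\,d\theta .
\]
Integrate this over $t$ and against $\nu(z)$, and do the same for $\Psi$. Since both immersions preserve orientation, we get
\begin{equation}\label{eq:Fw}
\int_{Z_T}\langle F_A\wedge\omega\rangle=-W_{\iota_+}(A_T)+W_{\iota_-}(A_{-T}).
\end{equation}
Put $G=F_A+\omega$. Adding \eqref{eq:FF} and \eqref{eq:Fw} gives
\[
L_{\iota_+}(A_T)-L_{\iota_-}(A_{-T})
=\frac12\bigl(\|G^+\|^2-\|G^-\|^2\bigr)-\frac12\int_{Z_T}\langle\omega\wedge\omega\rangle ,
\]
with $L^2$-norms over $Z_T$. The equation says that $G^+$ consists of auxiliary terms, so $\|G^+\|^2=o(1)$. Finally, $|H|\le\eps$ implies $|\int\langle\omega_\Phi\wedge\omega_\Psi\rangle|\le\eps^2I(\Phi,\Psi)$, and likewise for the other two products.
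\end{proof}

Write $\bar\Phi$ for the thick annulus obtained from $\Phi$ by reversing $t$ in both source and target. The following lemma will control the homotopy from the composite map to the identity.

\begin{lemma}\label{lem:geometry}
In the situation of Theorem~\ref{thm:stability}, there are tubes $\iota_0,\iota_1$ for $K_0,K_1$, a thick annulus $\Phi$ from $\iota_0$ to $\iota_1$, and a thick annulus $\Psi$ from $\iota_0$ to itself, such that
\[
I(\Phi,\Phi)=2d,\qquad I(\Xi,\Xi)=4d,\qquad I(\Xi,\Psi)=I(\Psi,\Psi)=I(\Psi,\Pi)=0 .
\]
Here $\Xi$ is a concatenation of $\Phi$ and $\bar\Phi$, and $\Pi=\mathrm{id}_\R\times\iota_0$.
\end{lemma}

\begin{proof}
Identify a neighbourhood of $K_0$ with $S^1\times\R^2$ using the framing. Let $K_0'=S^1\times\{z_0\}$, with $z_0\ne0$, be a parallel copy.

We carry out all moves in the complement of $K_0'$. A concordance from $K_0$ to $K_0\#R$ takes place in a small ball that misses $K_0'$. Each crossing change is a finger move along an arc with endpoints on the current knot. By general position, the arc can be taken to lie in $B$ and to miss $K_0'$. We do not isotope the knot between the moves, or at the end. The trace is an annulus in $\R\times(B\setminus K_0')$ with $d$ transverse double points, ending in a knot of type $K_1$.

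Thicken this annulus to $\Phi$, extending the framing of $K_0$. Choose the radius so small that \eqref{eq:overlap} holds, and that the image misses the product of $\R$ with the tube of the same radius around $K_0'$. This gives the first two identities.

Let $\Xi$ be a product for $|t|\ge T$. Choose a compactly supported function $\chi\colon\R\to[0,1]$ equal to one on $[-T,T]$. Regarding $D^2$ as a small disc in $\R^2$, set
\[
\Psi(t,\theta,z)=(t,\theta,z+\chi(t)z_0).
\]
For $|t|\le T$, the images of $\Xi$ and $\Psi$ are disjoint. For $|t|\ge T$, the forms $\Xi_*\nu$ and $\Psi_*\nu$ are both annihilated by $\partial_\theta$, so their wedge product vanishes. Hence $I(\Xi,\Psi)=0$. The latter argument applies on all of $Z$ to the pairs $(\Psi,\Psi)$ and $(\Psi,\Pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Take the tubes and annuli of Lemma~\ref{lem:geometry}. Choose $r>d\eps^2$ and $\kappa>0$ with $2r+\kappa<\ell$. Let $L_i=L_{\iota_i}+h_i$ with $h_i$ regular, and take all auxiliary terms sufficiently small. By Lemma~\ref{lem:energy}, the chain maps
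\[
\varphi\colon C(L_0)\to C(L_1),\qquad\bar\varphi\colon C(L_1)\to C(L_0)
\]
induced by $\Phi$ and $\bar\Phi$ raise the filtration by at most $r$.

We join $\bar\varphi\circ\varphi$ to the identity by three homotopies. The first shortens the neck, and ends at the map induced by $\Xi$. The estimate of Lemma~\ref{lem:energy} applies to each half, and $L_1$ decreases along the neck. So this homotopy raises the filtration by at most $2r$. The second interpolates linearly between $\omega_\Xi$ and $\omega_\Psi$, and the third between $\omega_\Psi$ and $\omega_\Pi$. By Lemmas~\ref{lem:energy} and~\ref{lem:geometry}, these also raise the filtration by at most $2r$.

It follows that the composition
\[
\HF^{(s-2r-\kappa,\,s+\kappa]}(L_0)\xrightarrow{\ \varphi\ }
\HF^{(s-r-\kappa,\,s+r+\kappa]}(L_1)\xrightarrow{\ \bar\varphi\ }
\HF^{(s-\kappa,\,s+2r+\kappa]}(L_0)
\]
is induced by the identity of $C(L_0)$. By Proposition~\ref{prop:local}(i), the two outer subquotients have the same generators, namely those with values near $s$. So the composition is an isomorphism. By Proposition~\ref{prop:local}(ii), we may choose $h_0$ such that the outer groups are $H_*(\SO;\F_2)\ne0$.

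Thus the middle group is non-zero for arbitrarily small $h_1$, and $\Spec_g(K_1)$ meets $[s-r-\kappa,s+r+\kappa]$. Since $\Spec_g(K_1)$ is closed, the theorem follows on letting $r\to d\eps^2$ and $\kappa\to0$.
\end{proof}

\section{Applications to torus knots}\label{sec:torus}

From here on, we only need to compute with representations.

\subsection{Critical values of torus knots}

The following description goes back to Klassen \cite{Kla}.

\begin{lemma}\label{lem:arcs}
Let $N=pq$. The conjugacy classes of non-abelian representations of the group of $T(p,q)$ form disjoint open arcs, and all these representations are rigid.
\begin{enumerate}[(i)]
\item Each arc is parametrised by the meridian angle $a\in(k\pi/N,k'\pi/N)$, for positive integers $k<k'$ divisible by neither $p$ nor $q$. It extends to a smooth path with abelian endpoints, and $\rho(\lambda_0)=e^{i(k\pi-Na)}$ along it. We say that the arc \emph{starts at} $k$.
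\item For every $k$ with $0<k<p$, exactly one arc starts at $k$, and it has $k'\ge k+2p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group is $\langle x,y\mid x^p=y^q\rangle$. We have $\mu=x^my^n$ with $mq+np=1$, and $\lambda_0=x^p\mu^{-N}$. A non-abelian representation sends the central element $x^p$ to $\pm1$. So $x\mapsto e^{\alpha v}$ and $y\mapsto e^{\beta w}$, where $v,w$ are unit vectors and $\alpha\in\frac\pi p\Z$, $\beta\in\frac\pi q\Z$ lie in $(0,\pi)$. For fixed $(\alpha,\beta)$, the conjugacy class is given by the angle $\gamma\in(0,\pi)$ between $v$ and $w$, and
\[
\cos a=\cos m\alpha\cos n\beta-\cos\gamma\,\sin m\alpha\sin n\beta .
\]
The coefficient of $\cos\gamma$ is non-zero, because $m$ is prime to $p$ and $n$ is prime to $q$. Hence $a$ is a regular parameter.

Any cocycle vanishes on the central element $x^p$, by irreducibility. So $\alpha$ and $\beta$ are stationary along it. If $a$ is stationary too, then so is $\gamma$, and the cocycle is a coboundary. This proves rigidity.

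At $\gamma\in\{0,\pi\}$ the representation is abelian, with $x\mapsto e^{iqa}$ and $y\mapsto e^{ipa}$. Thus $a=k\pi/N$ and $x^p\mapsto(-1)^k$, where
\[
k\pi/p\equiv\pm\alpha,\qquad k\pi/q\equiv\pm\beta\pmod{2\pi}.
\]
This proves (i), and shows that an endpoint determines its arc. The two signs agree at one end of the arc and differ at the other. Therefore $k'-k$ is a non-zero multiple of $2p$ or of $2q$.

For $0<k<p$, the pair $(\alpha,\beta)=(k\pi/p,k\pi/q)$ defines an arc with an endpoint at $k$. Its other endpoint is positive and differs from $k$ by at least $2p$, which proves (ii).
\end{proof}

Give $T(p,q)$ the framing $f$. We apply Lemma~\ref{lem:critical}(ii) to the path that first runs through abelian representations and then, if necessary, along an arc. This yields
\begin{align}
b&=fa, & S&=\tfrac12fa^2-g(b) &&\text{if $\rho$ is abelian,}\label{eq:abelian}\\
b&=k\pi+(f-N)a, & S&=\frac{\pi^2k^2}{2N}+\tfrac12(f-N)a^2-g(b) &&\text{on an arc starting at $k$.}\label{eq:arc}
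\end{align}

Our test functions are smoothed zigzags. For $n\in\Z$ and small $\delta>0$, let $g_n$ be a test function of slope $\eps$ with
\[
g_n(n\pi)=0,\qquad g_n'\ge0\text{ on }[n\pi,n\pi+\pi],\qquad g_n'=\eps\text{ on }[n\pi+\delta,n\pi+\pi-\delta].
\]
We write $\approx$ for equality up to an error that tends to zero with $\delta$. Thus $g_n(b)\approx\eps\cdot\operatorname{dist}(b,n\pi+2\pi\Z)$. At a solution of \eqref{eq:critical}, either $a=\eps$ or $b$ lies within $\delta$ of $\pi\Z$.

\begin{lemma}\label{lem:first}
Give $T(p,q)$ the framing $0$. Let $N=pq$ and $0<\eps<2\pi/N$, and put
\[
\sigma_N(\eps)=\frac{\max\{N\eps-\pi,0\}^2}{2N}.
\]
Every $\rho\in R_{g_1}(T(p,q))$ has $S(\rho)\approx-\pi\eps$, with one exception if $N\eps>\pi$. The exception is a single conjugacy class, with $a=\eps$ and $S\approx-\pi\eps+\sigma_N(\eps)$. For any $\ell<\sigma_N(\eps)$, its critical value is $\ell$-isolated once $\delta$ is small.
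\end{lemma}

\begin{proof}
An abelian solution has $b=0$. So it is trivial, and $S=-g_1(0)\approx-\pi\eps$.

A non-abelian solution has $a\le\eps<2\pi/N$, so it lies on the arc starting at $1$. There $b=\pi-Na$ lies in $[\pi-N\eps,0)$, which is bounded away from $-\pi$. If $b\approx0$, then $a\approx\pi/N$, and \eqref{eq:arc} gives $S\approx-\pi\eps$. Otherwise $a=\eps$. This is indeed a solution if $N\eps>\pi$, and
\[
S\approx\frac{\pi^2}{2N}-\frac{N\eps^2}{2}-\eps(2\pi-N\eps)=-\pi\eps+\sigma_N(\eps).
\]
It is Morse--Bott by Lemma~\ref{lem:critical}(iii). Since $\sigma_N(\eps)<\pi^2/12$, translates by $\pi^2\Z$ do not affect the isolation.
\end{proof}

\subsection{Gordian distance between torus knots}

We first show that nearby torus knots have nearly the same product of parameters.

\begin{proposition}\label{prop:product}
Let $N=pq$, $N'=p'q'$ and $d=u(T(p,q),T(p',q'))$. If $d<\max\{N,N'\}/32$, then $|N-N'|\le8d$.
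\end{proposition}

\begin{proof}
We may assume that $x=N/N'<1$. Give both knots the framing $0$, use the test function $g_1$, and let $\eps$ increase to $2\pi/N'$. Then $\sigma_{N'}(\eps)\to\pi^2/(2N')$, while
\[
4d\eps^2<\frac{16\pi^2d}{N'^2}<\frac{\pi^2}{2N'} .
\]
So Corollary~\ref{cor:stability} applies to the exceptional value of $K_0=T(p',q')$ in Lemma~\ref{lem:first}. In the limit, it shows that one of the numbers $0$ and $\sigma_N(2\pi/N')$ lies within $8\pi^2d/N'^2$ of $\pi^2/(2N')$. By the displayed inequality, this number is not $0$. Hence $x>1/2$, and
\[
\frac{8\pi^2d}{N'^2}\ \ge\ \frac{\pi^2}{2N'}\Bigl(1-\frac{(2x-1)^2}{x}\Bigr)
=\frac{\pi^2}{2N'}\,(1-x)\Bigl(4-\frac1x\Bigr)\ \ge\ \frac{\pi^2(N'-N)}{N'^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Let $K=T(p,q)$ and $K'=T(p',q')$ with $p<p'$, and let $d=u(K,K')$. If $q\le q'$, then $d\ge u(K')-u(K)\ge(q'-1)/2$, and we are done. It remains to show that $d\ge q/100$.

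Suppose that $d<q/100$. Then $q>100$, and Proposition~\ref{prop:product} gives
\begin{equation}\label{eq:close}
|N-N'|<0.08\,q,\qquad\text{and hence}\qquad 0.96<N'/N<1.04 .
\end{equation}
Let $m$ be an integer nearest to $q/4$, and set
\[
\tau=\frac mq\in[0.245,\,0.255],\qquad c=\frac53,\qquad\eps=\frac{c\pi}{q}.
\]
Give both knots the framing $f=N+m=q(p+\tau)$, and use the test function $g=g_p$. We measure critical values in units of $\pi^2/q$, so that both spectra have period $q$. We will find an isolated critical value of $K'$ that is far from all critical values of $K$.

\smallskip
\emph{Step 1: the non-abelian critical points.} Let $M$ be $N$ or $N'$, according to which knot we consider. By \eqref{eq:close}, $0<(f-M)\eps<\pi$. Consider an arc starting at $k$, and on it the points with $a\le\eps$. There $b=k\pi+(f-M)a$ stays in a compact subset of $(k\pi,k\pi+\pi)$. For small $\delta$, we therefore have $g'(b)=\eps$ if $k\equiv p\pmod 2$, and $g'(b)=-\eps$ otherwise.

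So critical points occur only on arcs with $k\equiv p\pmod 2$, at $a=\eps$. By \eqref{eq:arc}, their values are approximately
\[
v_k(M)=\frac{qk^2}{2M}-\frac{(f-M)c^2}{2q}.
\]

By Lemma~\ref{lem:arcs}(i), no arc of $K$ starts at $p$. Since $p<p'$, exactly one arc of $K'$ does. It covers the angles between $p\pi/N'$ and $3p\pi/N'$, and these include $\eps$ by \eqref{eq:close}. By Lemma~\ref{lem:critical}(iii), this arc contributes a Morse--Bott copy of $\SO$, with value approximately
\[
s=v_p(N')=\frac p2-\frac{\tau c^2}{2}+\frac{N'-N}{2q}\Bigl(c^2-\frac N{N'}\Bigr).
\]
Here $0.3402<\tau c^2/2<0.3542$, and the last term has absolute value less than $0.0728$. Thus
\begin{equation}\label{eq:target}
\frac p2-0.427<s<\frac p2-0.267 .
\end{equation}

If $k\equiv p\pmod2$ and $k\ne p$, then $|k^2-p^2|\ge4p-4\ge2p$. So $|v_k(M)-v_p(M)|\ge N/M>0.96$. It follows that all other non-abelian values of either knot differ from $s$ by more than $0.8$.

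\smallskip
\emph{Step 2: the abelian critical points.} By \eqref{eq:abelian}, their values are the same for both knots. If $a=\eps$, the value is at least
\[
\frac{c^2(p+\tau)}2-c>\frac p2 .
\]
Otherwise $b\approx j\pi$ for an integer $j\ge0$, and the value is approximately
\[
w_j=\frac{j^2}{2(p+\tau)}-
\begin{cases}0&\text{if }j\equiv p\pmod2,\\ c&\text{otherwise.}\end{cases}
\]
For each parity of $j$, these numbers increase with $j$. So it suffices to estimate four of them:
\begin{align*}
w_{p-2}&\le\frac p2-1, &
w_{p+1}&=\frac p2+1-\frac\tau2-c+\frac{(1-\tau)^2}{2(p+\tau)}<\frac p2-0.66,\\
w_p&\ge\frac p2-\frac\tau2>\frac p2-0.128, &
w_{p+3}&\ge\frac p2+3-\frac\tau2-c>\frac p2 .
\end{align*}
By \eqref{eq:target}, all abelian values differ from $s$ by more than $0.139$.

\smallskip
\emph{Step 3: translates.} All the values above lie between $-c$ and $c^2(p+\tau)/2$. For $v_k(M)$, the upper bound follows from $k\pi/M<\eps$ and $M<f$. Since $q\ge p+1$, we have
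\[
s+q-\frac{c^2(p+\tau)}{2}>\frac p9+0.2
\qquad\text{and}\qquad
-c-(s-q)>0.6 .
\]
So the translates of these values by non-zero multiples of $q$ differ from $s$ by more than $0.2$.

\smallskip
We now return to the original units, and put $\ell=0.13\,\pi^2/q$. For small $\delta$, the three steps show that $\Spec_g(K')$ contains an $\ell$-isolated value whose distance from $\Spec_g(K)$ exceeds $\ell$. On the other hand,
\[
4d\eps^2<\frac{4q}{100}\cdot\frac{25\pi^2}{9q^2}=\frac{\pi^2}{9q}<\ell .
\]
This contradicts Corollary~\ref{cor:stability}, applied to $K_0=K'$ and $K_1=K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
If one of the knots is trivial, or if the knots have opposite chirality, then their distance is the sum of their genera, by the slice genus bound. This leaves finitely many such pairs at distance $d$. Up to mirroring, we may thus assume that both knots are positive and non-trivial. If their braid indices differ, then $q,q'\le100d$ by Theorem~\ref{thm:torus}. If the braid indices agree, the distance is $(p-1)|q-q'|/2$ by Feller's theorem.
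\end{proof}

\section{Applications to connected sums}\label{sec:sums}

A non-trivial algebraic knot $K$ is the $(p,q)$-cable of a knot $C$, where $2\le p<q$. We set $N_K=pq$. Either $C$ is the unknot, or $C$ is a non-trivial algebraic knot and $q>pN_C$ \cite{EN}.

The unknotting number of $K$ equals its genus \cite{BW,KM93}. The genus formula for cables then gives, by induction,
\begin{equation}\label{eq:genus}
2u(K)=2p\,u(C)+(p-1)(q-1)<N_K .
\end{equation}

Killing the commutator subgroup of $\pi_C$ defines an epimorphism $\pi_K\to\pi_{T(p,q)}$ that preserves $\mu$ and $\lambda_0$. The next lemma says that for small meridian angles, this epimorphism loses nothing.

\begin{lemma}\label{lem:algebraic}
Let $\rho$ be a representation of $\pi_K$ with meridian angle $a<2\pi/N_K$.
\begin{enumerate}[(i)]
\item The representation $\rho$ and all its cocycles factor through $\pi_{T(p,q)}$.
\item If $a<\pi/N_K$, then $\rho$ is abelian.
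\item If $\rho$ is abelian and $a\ne\pi/N_K$, then all its cocycles factor through the abelianisation.
\end{enumerate}
\end{lemma}

\begin{proof}
We first deduce (ii) and (iii) from (i). Part (ii) follows from Lemma~\ref{lem:arcs}. Part (iii) is clear for $a=0$. For $a>0$, the adjoint representation splits as $\R\oplus\mathbb C$, with trivial action on $\R$ and with $\mu$ acting on $\mathbb C$ by $e^{2ia}$. The roots of the Alexander polynomial of $T(p,q)$ are $N_K$-th roots of unity, so $e^{2ia}$ is not among them. Hence every cocycle with values in $\mathbb C$ is a coboundary, which gives (iii).

We prove (i) by induction on the number of cablings. There is nothing to show if $C$ is trivial. Otherwise, the meridian of $C$ is a product of $p$ conjugates of $\mu$. So its angle is at most
\[
pa<\frac{2\pi}{q}<\frac{\pi}{N_C}.
\]
By (ii) and (iii) for $C$, the representation and its cocycles are trivial on the commutator subgroup of $\pi_C$. They therefore factor through $\pi_{T(p,q)}$.
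\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Let $N=N_K$ and $\pi/N<\eps<2\pi/N$. We use the test function $g_1$ and the $0$-framed knot $K_0=K\#-K$. Its group is the amalgamated product of $\pi_K$ and $\pi_{-K}$ along $\mu$, and its longitude is the product of the two longitudes.

Let $\rho\in R_{g_1}(K_0)$ be non-trivial, so that $0<a\le\eps$. By Lemmas~\ref{lem:arcs} and~\ref{lem:algebraic}, the summand $K$ contributes $\pi-Na\in(-\pi,0)$ to $b$ if $\rho$ is non-abelian on it. The summand $-K$ contributes the opposite amount in that case. An abelian summand contributes $0$.

Now $g_1'\le0$ on $[0,\pi]$, whereas $g_1'(b)=a>0$. So $\rho$ is non-abelian on $\pi_K$ and abelian on $\pi_{-K}$. Consequently, $R_{g_1}(K_0)$ and the function $S$ are exactly as in Lemma~\ref{lem:first}.

The exceptional representation, at $a=\eps$, is still rigid. Indeed, consider a cocycle along which $a$ is stationary. By Lemmas~\ref{lem:arcs} and~\ref{lem:algebraic}(i), we may subtract a coboundary so that it vanishes on $\pi_K$, and in particular on $\mu$. By Lemma~\ref{lem:algebraic}(iii), it then vanishes on $\pi_{-K}$ as well. Thus, for any $\ell<\sigma_N(\eps)$ and small $\delta$, the set $\Spec_{g_1}(K_0)$ contains an $\ell$-isolated value $s\approx-\pi\eps+\sigma_N(\eps)$.

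Let $n=u(K\#J)$, and let $R$ be the ribbon knot $J\#-J$. Then
\[
K_0\#R=(K\#J)\,\#-(K\#J).
\]
This knot is unknotted by $n$ crossing changes in the first summand and their mirror images in the second. The signs cancel in pairs, so the resulting unknot $U$ has induced framing $0$. Only the trivial representation lies in $R_{g_1}(U)$, and hence $\Spec_{g_1}(U)=-g_1(0)+\pi^2\Z$. The distance from $s$ to this set is approximately $\sigma_N(\eps)$.

Theorem~\ref{thm:stability} with $d=2n$ therefore forces $4n\eps^2\ge\sigma_N(\eps)$. Letting $\eps\to2\pi/N$, we obtain
\[
\frac{16\pi^2n}{N^2}\ge\frac{\pi^2}{2N},\qquad\text{that is,}\qquad u(K\#J)\ge\frac{N}{32}.
\]
Together with \eqref{eq:genus}, this proves both statements.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twist}]
Let $w\ge0$ be the absolute value of the linking number of the knot with the twisting circle. In the solid torus complementary to that circle, the knot is homotopic to the $(w,1)$-cable of the core, or to a trivial circle if $w=0$. Suppose that such a homotopy involves $d$ crossing changes.

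After twisting, the same crossing changes turn $K_n$ into a knot $T_n$ that is either trivial or, up to mirroring, a torus knot. By Theorem~\ref{thm:sum},
\[
u(K_n\#J)\ \ge\ u(T_n\#J)-d\ \ge\ \frac{u(T_n)}{16}-d\ \ge\ \frac{u(K_n)}{16}-2d .\qedhere
\]
\end{proof}

\begin{thebibliography}{DLVW22}

\bibitem[AB96]{AB} D.~Austin and P.~Braam, \emph{Equivariant Floer theory and gluing Donaldson polynomials}, Topology 35 (1996).

\bibitem[AD19]{AD} A.~Alishahi and N.~Dowlin, \emph{The Lee spectral sequence, unknotting number, and the knight move conjecture}, Topology Appl. 254 (2019).

\bibitem[AE20]{AE} A.~Alishahi and E.~Eftekhary, \emph{Knot Floer homology and the unknotting number}, Geom. Topol. 24 (2020).

\bibitem[Baa12]{Baa} S.~Baader, \emph{Scissor equivalence for torus links}, Bull. Lond. Math. Soc. 44 (2012).

\bibitem[BD95]{BD} P.~Braam and S.~Donaldson, \emph{Floer's work on instanton homology, knots and surgery}, The Floer memorial volume, Birkh\"auser, 1995.

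\bibitem[BH25]{BH25} M.~Brittenham and S.~Hermiller, \emph{Unknotting number is not additive under connected sum}, arXiv:2506.24088.

\bibitem[BH26]{BH26} M.~Brittenham and S.~Hermiller, \emph{Unknotting number and connected sums: the knots $4_1$ and $5_1$}, arXiv:2601.18757.

\bibitem[BL16]{BL} M.~Borodzik and C.~Livingston, \emph{Semigroups, $d$-invariants and deformations of cuspidal singular points of plane curves}, J. Lond. Math. Soc. 93 (2016).

\bibitem[BS18]{BS} J.~Baldwin and S.~Sivek, \emph{Stein fillings and $\SU$ representations}, Geom. Topol. 22 (2018).

\bibitem[BW84]{BW} M.~Boileau and C.~Weber, \emph{Le probl\`eme de J.~Milnor sur le nombre gordien des n{\oe}uds alg\'ebriques}, Enseign. Math. 30 (1984).

\bibitem[Dae20]{Dae} A.~Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. 169 (2020).

\bibitem[DKT26]{DKT} A.~Dranowski, Y.~Kabkov and D.~Tubbenhauer, \emph{Unknotting number is strictly subadditive for the trefoil}, arXiv:2611.29233.

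\bibitem[DLVW22]{DLVW} A.~Daemi, T.~Lidman, D.~S.~Vela-Vick and C.-M.~M.~Wong, \emph{Ribbon homology cobordisms}, Adv. Math. 408 (2022).

\bibitem[Don02]{Don} S.~Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

\bibitem[DS20]{DS} A.~Daemi and C.~Scaduto, \emph{Chern--Simons functional, singular instantons, and the four-dimensional clasp number}, arXiv:2007.13160.

\bibitem[EN85]{EN} D.~Eisenbud and W.~Neumann, \emph{Three-dimensional link theory and invariants of plane curve singularities}, Princeton University Press, 1985.

\bibitem[Fel14]{Fel} P.~Feller, \emph{Gordian adjacency for torus knots}, Algebr. Geom. Topol. 14 (2014).

\bibitem[Flo95]{Flo} A.~Floer, \emph{Instanton homology and Dehn surgery}, The Floer memorial volume, Birkh\"auser, 1995.

\bibitem[FP21]{FP} P.~Feller and J.~Park, \emph{Genus one cobordisms between torus knots}, Int. Math. Res. Not. (2021).

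\bibitem[Fuk96]{Fuk} K.~Fukaya, \emph{Floer homology of connected sum of homology $3$-spheres}, Topology 35 (1996).

\bibitem[GG05]{GG} J.-M.~Gambaudo and \'E.~Ghys, \emph{Braids and signatures}, Bull. Soc. Math. France 133 (2005).

\bibitem[Imo21]{Imo} H.~Imori, \emph{Instanton knot invariants with rational holonomy parameters and an application for torus knot groups}, arXiv:2108.13998.

\bibitem[IPT26]{IPT} H.~Imori, J.~Park and M.~Taniguchi, \emph{Unknotting number, ribbon concordance, and singular instantons}, arXiv:2607.12768.

\bibitem[KK90]{KK} P.~Kirk and E.~Klassen, \emph{Chern--Simons invariants of $3$-manifolds and representation spaces of knot groups}, Math. Ann. 287 (1990).

\bibitem[Kla91]{Kla} E.~Klassen, \emph{Representations of knot groups in $\SU$}, Trans. Amer. Math. Soc. 326 (1991).

\bibitem[KM93]{KM93} P.~Kronheimer and T.~Mrowka, \emph{Gauge theory for embedded surfaces, I}, Topology 32 (1993).

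\bibitem[KM04]{KM04} P.~Kronheimer and T.~Mrowka, \emph{Dehn surgery, the fundamental group and $\SU$}, Math. Res. Lett. 11 (2004).

\bibitem[KM11]{KM11} P.~Kronheimer and T.~Mrowka, \emph{Knot homology groups from instantons}, J. Topol. 4 (2011).

\bibitem[Kro05]{Kro} P.~Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. 70 (2005).

\bibitem[LMZ24]{LMZ} L.~Lewark, L.~Marino and C.~Zibrowius, \emph{Khovanov homology and refined bounds for Gordian distances}, arXiv:2409.05743.

\bibitem[ME19]{ME} M.~Miller Eismeier, \emph{Equivariant instanton homology}, Mem. Amer. Math. Soc., arXiv:1907.01091.

\bibitem[NST24]{NST} Y.~Nozaki, K.~Sato and M.~Taniguchi, \emph{Filtered instanton Floer homology and the homology cobordism group}, J. Eur. Math. Soc. 26 (2024).

\bibitem[Sch85]{Sch} M.~Scharlemann, \emph{Unknotting number one knots are prime}, Invent. Math. 82 (1985).

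\bibitem[Ush11]{Ush} M.~Usher, \emph{Boundary depth in Floer theory and its applications to Hamiltonian dynamics and coisotropic submanifolds}, Israel J. Math. 184 (2011).

\bibitem[Zem19]{Zem} I.~Zemke, \emph{Knot Floer homology obstructs ribbon concordance}, Ann. of Math. 190 (2019).

\end{thebibliography}

\end{document}
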